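\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\sm}{\setminus}
\newcommand{\norm}[1]{\|#1\|}
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\dist}{dist}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title[The Riesz transform on surfaces]{The exact $L^p$ range of the Riesz transform on every complete surface of finite type}
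\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the exponents $p$ for which the Riesz transform is $L^p$-bounded on any complete orientable surface that has finite topological type, or is parabolic of finite genus. Nothing is assumed about curvature, volume growth or the heat kernel. For $p>2$ there are exactly two obstructions: failure of a Muckenhoupt condition on the conformal factor, and failure of an inequality between the capacities of a pair of sets.
\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a complete, connected, noncompact Riemannian manifold with measure $\mu$ and nonnegative Laplacian $\Delta$. The Riesz transform $\cR=\nabla\Delta^{-1/2}$ is a contraction on $L^2$, and Strichartz \cite{Str} asked for which $M$ and $p$ it is bounded on $L^p$. As $C_c^\infty(M)$ is a core for $\Delta$ on $L^p$, this amounts to the inequality
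\begin{equation*}
(R_p):\quad \norm{\nabla u}_p\lesssim\norm{\Delta^{1/2}u}_p\qquad(u\in C_c^\infty(M)).
\end{equation*}
Chen, Jiang, Li and Li \cite{CJLL} recently proved the Coulhon--Duong conjecture that $(R_p)$ always holds for $1<p\le2$. What remains of the question is the range $p>2$.

In that range $(R_p)$ holds if the Ricci curvature is nonnegative \cite{Bak}, and more generally if the gradient of the heat semigroup is pointwise dominated \cite{CDLY}; see \cite{He} for integral curvature conditions. On doubling manifolds with a Poincar\'e inequality it is equivalent to gradient estimates for the heat semigroup or for harmonic functions \cite{ACDH,CJKS}. The range has been computed for particular shapes, such as cones \cite{Li}, manifolds with Euclidean ends \cite{CCH} and one-dimensional models \cite{HS}.

At the other extreme, $(R_p)$ fails for every $p>2$ on the connected sum of two planes \cite{CD} and on Vicsek manifolds \cite{CCFR}. Amenta \cite{Am} found many non-fractal examples by thickening spinal graphs. His argument rests on functions that separate two large sets and whose gradients are too small in $L^{p'}$. Our starting point is the question of how much of the failure of $(R_p)$ this mechanism explains.

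We answer it for surfaces. A surface of finite topological type is conformally an open part of a compact surface, so its metric is $wg_0$ for a smooth background metric $g_0$. Consider the conditions
\begin{align*}
(A_p):&\quad \Big(\fint_B w^{1-p/2}\Big)^{1/p}\Big(\fint_B w^{1-p'/2}\Big)^{1/p'}\lesssim1,\\
(C_p):&\quad \inf_{\mu(E)\le m}\capa_2(A_1\sm E,A_0\sm E)^{1/2}\lesssim m^{\frac1p-\frac12}\capa_{p'}(A_1,A_0)^{1/p'},
\end{align*}
the first for all $g_0$-balls $B$, the second for all sets $A_0,A_1$ and all $m>0$. Our main result, Theorem \ref{thm:main}, is that for $p>2$
\begin{equation*}
(R_p)\quad\Longleftrightarrow\quad(A_s)\text{ and }(C_s)\text{ hold for some }s>p.
\end{equation*}
This settles Strichartz's question for all simply connected surfaces, among others. The theorem also covers parabolic surfaces of finite genus with infinitely many ends, and so every surface obtained by thickening a recurrent tree. Neither condition refers to solutions of an equation, and the surface need not be doubling or have bounded geometry.

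The division of $(R_p)$ into a bound for the Hodge projector and a reverse inequality is due to Auscher and Coulhon \cite{AC}. The first part is governed by $(A_p)$, much as for the Bergman projection of a plane domain \cite{Hed}. The difficulty lies in the second. Condition $(C_p)$ controls the diffusion at one time scale, whereas $(R_p)$ involves all scales at once. We assign a time scale to each point by solving an obstacle problem, and show that this scale varies little on suitable conformal discs. The obstacle problem is that of the divisible sandpile \cite{LP}. A fractional one is used for a different purpose in \cite{CJLL}, following Ouyang, Spector and Stockdale. We also use Maz'ya's truncation method \cite{Maz} and the martingale decomposition of Lyons and Zheng \cite{LZ}.

\section*{Notation}

Functions are real-valued unless we say otherwise. Vector fields are identified with $1$-forms. Norms and unmarked integrals refer to the metric and measure of $M$, and $p'=p/(p-1)$. We put $\cE(f,u)=\int\nabla f\cdot\nabla u$, $\cE(f)=\cE(f,f)$ and $\cH=W^{1,2}(M)$. The Hodge projector $\Pi=\cR\cR^*$ is the orthogonal projection onto the $L^2$-closure of $\nabla C_c^\infty(M)$. Implicit constants may depend on $M$ and on the exponents.

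\section{Tame surfaces}

\begin{definition}
A complete noncompact surface $(M,g)$ is \emph{tame} if it is conformally equivalent to $X^\circ\sm Z$, where $X$ is a compact connected Riemann surface, possibly with boundary, $X^\circ=X\sm\partial X$, and $Z\subset X^\circ$ is compact and polar.
\end{definition}

\begin{example}
An orientable surface of finite topological type is tame, with $Z$ finite, since each end is conformally a punctured disc or an annulus. An orientable parabolic surface of finite genus embeds in a closed Riemann surface with polar complement, so it is tame with $\partial X=\emptyset$. See \cite{AS} for these classical facts.
\end{example}

From now on $M=X^\circ\sm Z$ is tame. Let $\widehat X$ be the double of $X$, or $X$ itself if $\partial X=\emptyset$. Fix a smooth conformal metric $g_0$ on $\widehat X$, invariant under the reflection, with area $\nu$. Write $g=wg_0$ and extend $w$ evenly. Averages $\fint$ are taken with respect to $\nu$. For a $1$-form $h$,
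\begin{equation}\label{eq:conf}
\norm{h}_a^a=\int_X|h|_{g_0}^a\,w^{1-a/2}\,d\nu .
\end{equation}
In particular $\cE$ does not depend on $w$.

Let $\cF=W_0^{1,2}(X,g_0)$, which contains the constants if $\partial X=\emptyset$. As $Z$ is polar, $C_c^\infty(M)$ is dense in $\cF$. Thus $\cF$ is the extended Dirichlet space of $M$, the range of $\Pi$ is $\nabla\cF$, and $\cH=\cF\cap L^2(\mu)$. Let $\cD\subset\cF$ consist of the $g_0$-Lipschitz functions vanishing on $\partial X$.

\begin{definition}
Let $p>2$. We say that $(A_p)$ holds if the inequality so labelled in the introduction holds for all balls of $(X,g_0)$. Equivalently, $w^{1-p/2}$ is a Muckenhoupt $A_p$ weight on $\widehat X$.
\end{definition}

We use the standard theory of these weights freely \cite[Chapter V]{St}. By the reverse H\"older inequality, $(A_p)$ implies $(A_s)$ for some $s>p$.

\begin{lemma}\label{lem:hodge}
For $p>2$, the projector $\Pi$ is bounded on $L^p$ if and only if $(A_p)$ holds.
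\end{lemma}

\begin{proof}
The Hodge projector of $\widehat X$ is a classical pseudodifferential operator of order zero, and $\Pi$ is its restriction to odd forms (or the whole operator, if $\partial X=\emptyset$). So $(A_p)$ is sufficient, by \eqref{eq:conf} and the weighted Calder\'on--Zygmund theorem.

Conversely, suppose $\Pi$ is bounded, and put $v=w^{1-p/2}$. Represent a real form by its $(1,0)$ part $h\,dz$. Multiplication of $h$ by $i$ is an isometry, so the conjugate-linear part $S$ of $\Pi$ is bounded on $L^p(v\,d\nu)$. Up to a constant, its kernel is $\partial_z\partial_\zeta$ of the Green function. In a conformal chart this is $c(z-\zeta)^{-2}+O(1)$ with $c\ne0$. The same holds in a boundary half-disc, because $\partial_z\partial_\zeta$ annihilates the reflected term $\log|z-\bar\zeta|$.

Let $B$ be a small coordinate disc centred in $X$ and intersected with $X$. Let $B'$ be its translate by $100$ radii, parallel to the boundary in a boundary chart. If $h\ge0$ is supported in $B$, then $|Sh|\gtrsim\fint_Bh$ on $B'$, so
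\begin{equation*}
\Big(\fint_Bh\Big)^p\int_{B'}v\,d\nu\lesssim\int_Bh^pv\,d\nu .
\end{equation*}
We apply this first to bounded $h$ with compact support in $M$, and extend it by monotone convergence. Exchanging $B$ and $B'$ and taking $h=\one_{B'}$ gives $\int_Bv\,d\nu\lesssim\int_{B'}v\,d\nu$. Taking $h=v^{1-p'}$ on compact subsets of $B\cap M$ then gives $(A_p)$ for small balls. In particular $v$ and $v^{1-p'}$ are integrable, which deals with large balls.
\end{proof}

Fix a finite conformal atlas of $\widehat X$ in which $g_0$ is comparable to the Euclidean metric. A \emph{disc} will mean a Euclidean disc $B$ in a chart such that $2B$ lies in the chart and in $X^\circ$. It may contain points of $Z$, and may have infinite area in $M$. Put
\begin{equation*}
w_B=\exp\fint_B\log w,\qquad\tau_B=w_B\,\nu(B),\qquad\gamma_B=\Big(\frac{w_B}{w}\Big)^{1/2}\one_B,
\end{equation*}
and let $[F]_B=\nu(F\cap B)/\nu(B)$. Condition $(A_s)$ says that the power means of $w$ of orders $1-s/2$ and $1-s'/2$ are comparable. The means in between are then comparable to $w_B$. Hence $w^{1-a/2}$ is an $A_a$ weight for $s'\le a\le s$, and $w_{2B}\simeq w_B$. For $s'<a<s$, H\"older's inequality gives $c=c(a,s)>0$ such that
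\begin{equation}\label{eq:gamma}
\int\gamma_B^a\simeq\tau_B,\qquad\int_F\gamma_B^a\lesssim[F]_B^c\,\tau_B .
\end{equation}

\section{Capacities and resolvent estimates}

\begin{definition}
For measurable $A_0,A_1\subset M$ let
\begin{equation*}
\capa_a(A_1,A_0)=\inf\{\norm{\nabla f}_a^a: f\in\cF,\ f\ge1\text{ a.e. on }A_1,\ f\le0\text{ a.e. on }A_0\}.
\end{equation*}
For $p>2$ we say that $(C_p)$ holds if the inequality so labelled in the introduction holds for all $A_0,A_1$ and $m>0$.
\end{definition}

Thus two sets that can be separated cheaply in $L^{p'}$ can also be separated with little energy, once a controlled area has been discarded from them. The condition is invariant under bi-Lipschitz changes of metric.

Let $J_t=(1+t\Delta)^{-1}$. Add a point $\infty$ to $M$, at which all functions vanish, and give it the missing mass $1-J_t1(x)$ of the kernel $J_t(x,\cdot)$. This mass is zero if $\partial X=\emptyset$, since $M$ is then parabolic. Let $\pi_t$ be the symmetric measure on $(M\cup\{\infty\})^2\sm\{(\infty,\infty)\}$ that equals $\mu(dx)J_t(x,dy)$ for $x\in M$. Put
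\begin{equation*}
D_tf(x,y)=t^{-1/2}\big(f(x)-f(y)\big).
\end{equation*}
For bounded $f,u\in\cF$ we have $f-J_tf\in\cH$, $\cE(f-J_tf)\le\cE(f)$, and
\begin{gather}
\cE(J_tf)+t^{-1}\norm{f-J_tf}_2^2=\cE(J_tf,f)\le\cE(f),\label{eq:spec}\\
2\,\cE(J_tf,u)=\int D_tf\,D_tu\,d\pi_t .\label{eq:jump}
\end{gather}
On $\cH$ these follow from the spectral theorem and the symmetry of $J_t$. They extend because a bounded element of $\cF$ is a limit, in energy and almost everywhere, of a uniformly bounded sequence in $\cH$. By truncation, $\norm{D_tf}_{L^2(\pi_t)}^2\le2\cE(f)$ for every $f\in\cF$.

\begin{proposition}\label{prop:nec}
For $p>2$, $(R_p)$ implies $(C_p)$.
\end{proposition}

\begin{proof}
Let $q=p'$ and let $f$ be admissible for $(A_1,A_0)$, with $0\le f\le1$ and $0<\norm{\nabla f}_q<\infty$. Put $F=\cR^*\nabla f$, so that $\norm F_q\lesssim\norm{\nabla f}_q$. The moment inequality $\norm{\Delta^{1/2}u}_a^2\lesssim\norm u_a\norm{\Delta u}_a$ shows that $\Delta^{1/2}J_t$ has norm $\lesssim t^{-1/2}$ on $L^a$ for $1\le a\le\infty$. Now $f-J_tf=t\Delta^{1/2}J_tF$ and $J_tF=\Delta^{1/2}J_tf$, so
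\begin{gather*}
\norm{f-J_tf}_q\lesssim t^{1/2}\norm{\nabla f}_q,\\
\cE(J_tf)=\norm{J_tF}_2^2\le\norm{J_tF}_\infty^{2-q}\norm{F}_q^q\lesssim t^{q/2-1}\norm{\nabla f}_q^q .
\end{gather*}
Choose $t$ so that $t^{q/2}\norm{\nabla f}_q^q$ is a small fixed multiple of $m$. Then $E=\{|f-J_tf|>1/3\}$ has measure at most $m$. The function $(3J_tf-1)_+$ is admissible for $(A_1\sm E,A_0\sm E)$ and has energy $\lesssim m^{1-2/q}\norm{\nabla f}_q^2$.
\end{proof}

\begin{remark}
With $\cF$ the extended Dirichlet space, this proof works on every complete manifold.
\end{remark}

For the converse we need a probabilistic estimate that uses neither $(A_p)$ nor $(C_p)$. It is proved in Section \ref{sec:LZ}.

\begin{lemma}\label{lem:LZ}
Let $f\in\cD$ and $t>0$.
\begin{enumerate}
\item[(a)] $\norm{D_tf}_{L^a(\pi_t)}\lesssim\norm{\nabla f}_a$ for $2\le a<\infty$.
\item[(b)] Suppose $V\ge0$ is bounded and $\int V\psi^2\le\varepsilon(\norm\psi_2^2+t\cE(\psi))$ for all $\psi\in\cH$. Then for $\lambda>0$,
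\begin{equation*}
\int_{|D_tf|>\lambda}|D_tf|^2\,d\pi_t\lesssim\frac{\varepsilon}{\lambda^2}\cE(f)+\int_{|\nabla f|^2>V}|\nabla f|^2 .
\end{equation*}
\end{enumerate}
\end{lemma}

\emph{Until the end of Section \ref{sec:scale} we assume $(A_s)$ and $(C_s)$ for some $s>2$, and we fix $q\in(s',2)$.} By Lemma \ref{lem:hodge}, $\Pi$ is then bounded on $L^a$ for $s'\le a\le s$.

\begin{lemma}\label{lem:single}
For $t>0$ and bounded $f\in\cF$,
\begin{gather}
\norm{D_tf}_{L^q(\pi_t)}+t^{-1/2}\norm{f-J_tf}_q+\norm{\nabla J_tf}_q\lesssim\norm{\nabla f}_q,\label{eq:Lq}\\
\cE(J_tf)+t^{-1}\norm{f-J_tf}_2^2\lesssim\big(t^{-1/2}\norm f_\infty\big)^{2-q}\norm{\nabla f}_q^q .\label{eq:bdd}
\end{gather}
\end{lemma}

\begin{proof}
Write $\sigma=s'$. For any $A_0,A_1,E$, the $L^2$ bound for $D_t$ gives
\begin{equation*}
\pi_t\big(A_1\times(A_0\cup\{\infty\})\big)\le2\mu(E)+2t\capa_2(A_1\sm E,A_0\sm E).
\end{equation*}
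Applying $(C_s)$ and optimising in $m$ bounds the left side by $Ct^{\sigma/2}\capa_\sigma(A_1,A_0)$.

Let $0\le f\in\cF$ and $\ell>0$. If $f(x)-f(y)>2\ell$, then $f(x)\ge(k+1)\ell$ and $f(y)\le k\ell$ for some integer $k\ge0$. The $\sigma$-capacity of this pair of level sets is at most $\ell^{-\sigma}\int_{k\ell<f<(k+1)\ell}|\nabla f|^\sigma$. Sum over $k$, and treat a general $f\in\cF$ through its positive and negative parts. This gives
\begin{equation*}
\pi_t\{|D_tf|>\lambda\}\lesssim\lambda^{-\sigma}\norm{\nabla f}_\sigma^\sigma .
\end{equation*}
So the linear map $h\mapsto D_tf$, where $\nabla f=\Pi h$, is of weak type $(\sigma,\sigma)$ and strong type $(2,2)$. Interpolation bounds the first term of \eqref{eq:Lq}, and Jensen's inequality bounds the second.

For the third, let $h$ be a smooth compactly supported form and write $\Pi h=\nabla u$. Then $u\in\cD$ by elliptic regularity. By \eqref{eq:jump} and Lemma \ref{lem:LZ}(a),
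\begin{equation*}
|\langle\nabla J_tf,h\rangle|=|\cE(J_tf,u)|\lesssim\norm{\nabla f}_q\norm{\nabla u}_{q'}\lesssim\norm{\nabla f}_q\norm h_{q'}.
\end{equation*}
Finally, \eqref{eq:bdd} follows from \eqref{eq:spec}, \eqref{eq:jump}, \eqref{eq:Lq} and $|D_tf|\le2t^{-1/2}\norm f_\infty$.
\end{proof}

A consequence is that Hardy inequalities pass from $L^2$ to weak $L^q$.

\begin{lemma}\label{lem:hardy}
Suppose $W\ge0$ and $\int W^2\psi^2\le\cE(\psi)+t^{-1}\norm\psi_2^2$ for all $\psi\in\cH$. Then
\begin{equation*}
\norm{Wb}_{q,\infty}\lesssim\norm{\nabla b}_q+t^{-1/2}\norm b_q\qquad(b\in\cH).
\end{equation*}
\end{lemma}

\begin{proof}
We estimate $\mu\{W|b|>\lambda\}$. Chebyshev's inequality handles the set where $|b|>\lambda t^{1/2}$. For $k\in\ZZ$ with $2^{k+1}\le\lambda t^{1/2}$ put
\begin{equation*}
b_k=\min\big((|b|-2^k)_+,2^k\big),\qquad\psi_k=J_{4^k/\lambda^2}\,b_k .
\end{equation*}
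Where $2^{k+1}\le|b|<2^{k+2}$ and $W|b|>\lambda$, we have $b_k=2^k$, so either $|b_k-\psi_k|\ge2^{k-1}$ or $W\psi_k>\lambda/8$. By \eqref{eq:Lq}, the first alternative occurs on a set of measure $\lesssim\lambda^{-q}\norm{\nabla b_k}_q^q$. By the hypothesis and \eqref{eq:bdd}, the second occurs on a set of measure
\begin{equation*}
\lesssim\lambda^{-2}\big(\cE(\psi_k)+t^{-1}\norm{b_k}_2^2\big)\lesssim\lambda^{-q}\norm{\nabla b_k}_q^q+\lambda^{-2}t^{-1}2^{k(2-q)}\norm b_q^q .
\end{equation*}
Now sum over $k$, using $\sum_k|\nabla b_k|^q\le|\nabla b|^q$.
\end{proof}

\section{A scale function and approximation on small sets}\label{sec:scale}

The function $T$ constructed next is the local time scale mentioned in the introduction. Inequality \eqref{eq:T} has two uses. It shows that $\log T$ varies slowly, and that the set where $G$ is large is rarely visited on the time scale $T$.

\begin{lemma}\label{lem:T}
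Let $0\le G\in L^1\cap L^\infty$ with $\int G<\mu(M)$. For each $\kappa>0$ there is $0\le T\in\cH$ such that $\mu\{T>0\}\le\int G$ and
\begin{equation}\label{eq:T}
\int\psi^2\Big(\frac{G}{T+\theta}+\frac12|\nabla\log(T+\theta)|^2\Big)\le2\cE(\psi)+\frac1\theta\norm\psi_2^2
\end{equation}
for all $\psi\in\cH$ and $0<\theta\le1/\kappa$. As $\kappa\to0$, $\kappa T\to0$ in $\nu$-measure.
\end{lemma}

\begin{proof}
Let $T$ minimise $\frac12\cE(T)+\frac\kappa2\norm T_2^2+\int T-\int GT$ among nonnegative elements of $\cH$. The functional is convex, coercive and lower semicontinuous, so $T$ exists and lies in $L^1$. Whenever $\varphi\in\cH\cap L^1$ and $T+\varphi\ge0$,
\begin{equation*}
\cE(T,\varphi)+\int(1+\kappa T-G)\varphi\ge0 .
\end{equation*}
Take $\varphi=-\min(T,\delta)$, divide by $\delta$ and let $\delta\to0$. This gives the bound on $\mu\{T>0\}$.

For bounded $\psi$, the choice $\varphi=\psi^2/(T+\theta)$ gives
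\begin{equation*}
\int\psi^2\Big(\frac G{T+\theta}+|\nabla\log(T+\theta)|^2\Big)\le2\int\psi\nabla\psi\cdot\nabla\log(T+\theta)+\int\psi^2\,\frac{1+\kappa T}{T+\theta}.
\end{equation*}
The last fraction is at most $1/\theta$. Young's inequality yields \eqref{eq:T}, and truncation removes the boundedness of $\psi$.

Comparison with the zero function gives $\norm{\kappa T}_2\le2\norm G_2$ and $\cE(\kappa T)\le4\kappa\norm G_2^2$. By the Poincar\'e inequality on $X$, any sequence $\kappa\to0$ has a subsequence along which $\kappa T$ tends almost everywhere to a constant. The constant is zero because $\mu\{T>0\}\le\int G<\mu(M)$.
\end{proof}

To use \eqref{eq:T} on a disc we need a test function. An ordinary bump will not do, since the disc may have very large area in $M$. Here we use that $M$ is a surface.

\begin{lemma}\label{lem:psi}
For each $\varepsilon\in(0,1)$ there are $L,C_\varepsilon$ with the following property. For every disc $B$ there is $\psi\in\cH$ with $0\le\psi\le1$ and
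\begin{equation*}
\cE(\psi)+\frac{\norm\psi_2^2}{L\tau_B}\le C_\varepsilon,\qquad\int_B|\nabla\psi|^2+\fint_B(1-\psi)\lesssim\varepsilon .
\end{equation*}
\end{lemma}

\begin{proof}
Rescale the coordinate $z$ so that $B$ is the unit disc. Let $\varphi$ be a fixed smooth complex-valued function, supported in $2B$ and equal to $z$ on $B$. Then $\cE(\varphi)\lesssim1$, and $\norm{\nabla\varphi}_q^q\lesssim\tau_B^{1-q/2}$ by $(A_s)$. Put $u=J_{L\tau_B}\varphi$ and $b=\varphi-u$. By \eqref{eq:bdd},
\begin{equation*}
\cE(u)+(L\tau_B)^{-1}\norm b_2^2\lesssim L^{q/2-1}.
\end{equation*}

A point has zero capacity in the plane. So there is a smooth $F\colon\CC\to[0,1]$ with $F(0)=0$, $F=1$ on $\{|z|^2\ge\varepsilon\}$, and Dirichlet integral at most $\varepsilon$. Let $\psi=F(b)$. The first estimate holds because $F$ is Lipschitz and $\cE(b)\le\cE(\varphi)$.

On $B$ we have $\psi=F(z-u)$. If $c$ is the Euclidean mean of $u$ on $B$, then $u-c\to0$ in the Euclidean space $W^{1,2}(B)$ as $L\to\infty$, uniformly in $B$. Both $F$ and $|\nabla F|^2$ are bounded and Lipschitz. Hence, with Euclidean integrals,
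\begin{equation*}
\int_B|\nabla\psi|^2+\int_B(1-\psi)\lesssim\int_B\big(|\nabla F|^2+1-F\big)(z-c)+o(1)\lesssim\varepsilon+o(1).
\end{equation*}
Take $L$ large.
\end{proof}

\begin{lemma}\label{lem:osc}
Let $\delta\in(0,1/2)$. There is $N_0(\delta)$, and for $N\ge N_0(\delta)$ there is $K_0(\delta,N)$, such that the following holds with $\theta_j=2^{jN}$. Let $B$ be a disc, and suppose in Lemma \ref{lem:T} that $G\ge K_0\min(\gamma_B^2,1)$. Then for all sufficiently small $\kappa$ there is $j\in\ZZ$ with
\begin{equation*}
\theta_j\le1/\kappa,\qquad[\theta_j<T<\theta_{j+2}]_B\ge1-2\delta .
\end{equation*}
\end{lemma}

\begin{proof}
Take $\psi$ from Lemma \ref{lem:psi}, with $\varepsilon\ll\delta^2$. Suppose $L\tau_B\le\theta_i\le1/\kappa$, and put $\chi=\min(1,N^{-1}\log_2^+(T/\theta_i))$. Since $|\nabla\chi|\lesssim N^{-1}|\nabla\log(T+\theta_i)|$, inequality \eqref{eq:T} gives
\begin{equation*}
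\int_B|\nabla(\chi\psi)|^2\lesssim\varepsilon+C_\varepsilon N^{-2}.
\end{equation*}
For large $N$, the Euclidean Poincar\'e inequality and the bound on $\fint_B(1-\psi)$ therefore give a constant $c$ with $\fint_B|\chi-c|\le\delta/2$. Consequently
\begin{equation}\label{eq:alt}
[T\le\theta_i]_B\le\delta\quad\text{or}\quad[T\ge\theta_{i+1}]_B\le\delta .
\end{equation}

Let $i_0$ be the least index with $\theta_{i_0}\ge L\tau_B$. Let $Y$ be the part of $B$ where $T\le\theta_{i_0}$ and $\psi\ge1/2$. For small $\kappa$, \eqref{eq:T} gives
\begin{equation*}
K_0\int_Y\min(w_B,w)\,d\nu\le\int_YG\lesssim C_\varepsilon2^NL\,w_B\,\nu(B).
\end{equation*}
Also $[w<\lambda w_B]_B\lesssim\lambda^{s/2-1}$ for all $\lambda>0$, by $(A_s)$. So $[Y]_B\le\delta/2$ if $K_0$ is large, and then $[T\le\theta_{i_0}]_B\le\delta$.

Let $j\ge i_0$ be the largest index with $[T\le\theta_j]_B\le\delta$. Since $\kappa T\to0$ in measure, $\theta_{j+1}\le1/\kappa$ for small $\kappa$. Now apply \eqref{eq:alt} with $i=j+1$.
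\end{proof}

The next result is the core of the argument. It replaces a sum of bumps, whose support may have infinite area, by a function supported on a set of controlled area.

\begin{proposition}\label{prop:approx}
Fix $a\in(q,2)$, $C_0\ge1$ and $\varepsilon\in(0,1)$. Let $\cB$ be a finite family of discs such that, for each $k\in\ZZ$, those with $2^k\le w_B<2^{k+1}$ overlap at most $C_0$ times. Let
\begin{equation*}
f=\sum_{B\in\cB}f_B,\qquad\tau=\sum_{B\in\cB}\tau_B,
\end{equation*}
where $f_B\in\cD$ is supported in $B$ and $|\nabla f_B|\le\gamma_B$. Then there is $\beta\in\cH$ with
\begin{equation*}
\mu\{\beta\ne0\}+\cE(\beta)\le C\tau,\qquad\norm{\nabla(f-\beta)}_a\le\varepsilon\tau^{1/a},\qquad\norm{\nabla(f-\beta)}_2\le\varepsilon\tau^{1/2}.
\end{equation*}
The constant $C$ is independent of $\cB$ and of the $f_B$.
\end{proposition}

\begin{proof}
We will choose $\delta$ and $\lambda$ small, then $N\ge N_0(\delta)$ large, then $K\ge K_0(\delta,N)$ large. Implicit constants do not depend on these parameters.

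At each point the nonzero numbers $\gamma_B$ fall into dyadic ranges with bounded multiplicity. So for any sets $F_B$ and $s'<r<s$, \eqref{eq:gamma} gives
\begin{equation}\label{eq:sum}
\Big\|\sum_B\gamma_B\one_{F_B}\Big\|_r^r\lesssim\sum_B\int_{F_B}\gamma_B^r\lesssim\tau\max_B[F_B]_B^c .
\end{equation}
In particular $\Gamma=\sum_B\gamma_B$ satisfies $\norm\Gamma_r^r\lesssim\tau$. Put $G=K\min(\Gamma^2,1)$, so that $\int G\lesssim K\tau$. If $\int G\ge\mu(M)$, take $\beta=f$. Otherwise take $T$ from Lemma \ref{lem:T}, with $\kappa$ so small that Lemma \ref{lem:osc} provides an index $j(B)$ for every $B\in\cB$.

\textbf{Step 1: the construction.}
Define
\begin{equation*}
U_j=\{\theta_j<T<\theta_{j+2}\},\qquad f_j=\sum_{j(B)=j}f_B,\qquad\Gamma'=\sum_B\gamma_B\one_{M\sm U_{j(B)}}.
\end{equation*}
Then $\sum_j|\nabla f_j|\le\Gamma$ and $\sum_j|\nabla f_j|\one_{M\sm U_j}\le\Gamma'$. By \eqref{eq:sum}, $\norm{\Gamma'}_r^r\lesssim\delta^c\tau$ for $r=a$ and $r=2$.

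Let $\eta$ be the piecewise linear function equal to $1$ on $[0,2]$ and to $0$ outside $(-1,3)$. For each index $j$ that occurs, put
\begin{equation*}
t_j=\theta_{j-1},\qquad u_j=J_{t_j}f_j,\qquad b_j=f_j-u_j,\qquad\eta_j=\eta(N^{-1}\log_2T-j),
\end{equation*}
and set $\beta=\sum_j\eta_jb_j$. Then $\beta\in\cH$ and $\mu\{\beta\ne0\}\le\mu\{T>0\}\lesssim K\tau$. Moreover
\begin{equation}\label{eq:error}
\nabla(f-\beta)=\sum_j(1-\eta_j)\nabla f_j+\Theta,\qquad\Theta=\sum_j(\eta_j\nabla u_j-b_j\nabla\eta_j).
\end{equation}
The first sum is bounded by $\Gamma'$. At almost every point, at most four terms of $\Theta$ are nonzero.

\textbf{Step 2: $\Theta$ is bounded in weak $L^q$.}
By \eqref{eq:T} with $\theta=t_j$,
\begin{equation}\label{eq:cut}
\int\psi^2|\nabla\eta_j|^2\lesssim N^{-2}\big(\cE(\psi)+t_j^{-1}\norm\psi_2^2\big)\qquad(\psi\in\cH).
\end{equation}
Lemma \ref{lem:hardy} and \eqref{eq:Lq} give $\norm{b_j\nabla\eta_j}_{q,\infty}+\norm{\nabla u_j}_q\lesssim\norm{\nabla f_j}_q$. By bounded overlap,
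\begin{equation}\label{eq:weak}
\norm\Theta_{q,\infty}^q\lesssim\sum_j\norm{\nabla f_j}_q^q\le\norm\Gamma_q^q\lesssim\tau .
\end{equation}

\textbf{Step 3: $\Theta$ is small in $L^2$.}
By \eqref{eq:cut} and \eqref{eq:spec}, $\norm{b_j\nabla\eta_j}_2^2\lesssim N^{-2}\cE(f_j)$. To estimate $\cE(u_j)$, let $V_j=K^{-1/2}G\one_{U_j}$. By \eqref{eq:T} again,
\begin{equation*}
\int V_j\psi^2\le2^{3N+2}K^{-1/2}\big(\norm\psi_2^2+t_j\cE(\psi)\big).
\end{equation*}
The inequality $|\nabla f_j|^2>V_j$ can hold only outside $U_j$ or where $\Gamma^2>K^{1/2}$.

By \eqref{eq:spec} and \eqref{eq:jump}, $\cE(u_j)\le\int|D_{t_j}f_j|^2\,d\pi_{t_j}$. We use \eqref{eq:Lq} where $|D_{t_j}f_j|\le\lambda$, and Lemma \ref{lem:LZ}(b) elsewhere. Summing over $j$,
\begin{equation*}
\norm\Theta_2^2\lesssim\Big(N^{-2}+\lambda^{2-q}+\frac{2^{3N}}{\lambda^2K^{1/2}}\Big)\tau+\norm{\Gamma'}_2^2+\int_{\Gamma^2>K^{1/2}}\Gamma^2 .
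\end{equation*}
For a fixed $r\in(2,s)$, the last integral is $\lesssim K^{-(r-2)/4}\tau$. Choosing the parameters in the stated order thus makes $\norm\Theta_2^2/\tau$ as small as we wish. By interpolation with \eqref{eq:weak}, the same is true of $\norm\Theta_a^a/\tau$. Now \eqref{eq:error} gives the two error bounds, and $\cE(\beta)\lesssim\tau$ follows from $\cE(f)\lesssim\tau$.
\end{proof}

\section{Riesz transform boundedness for tame surfaces}

Two elementary facts will let us sum the approximations.

\begin{lemma}\label{lem:elem}
\begin{enumerate}
\item[(a)] If $\beta\in\cH$ vanishes outside a set $U$ of finite measure, then $\norm{\Delta^{1/2}\beta}_1\le2\mu(U)^{1/2}\cE(\beta)^{1/2}$.
\item[(b)] Let $1\le a_0<r<a_1<\infty$. If $\norm{h_n}_{a_i}^{a_i}\le\tau_n$ for $i=0,1$ and all $n\in\ZZ$, then $\norm{\sum_n2^nh_n}_r^r\lesssim\sum_n2^{nr}\tau_n$.
\end{enumerate}
\end{lemma}

\begin{proof}
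(a) The operator $P_y=e^{-y\Delta^{1/2}}$ is a contraction on $L^1$, so
\begin{equation*}
\int_{M\sm U}|\beta-P_y\beta|\le\int_U\big(|\beta|-|P_y\beta|\big)\le\int_U|\beta-P_y\beta|.
\end{equation*}
Divide by $y$, let $y\to0$, and apply Cauchy--Schwarz on $U$.

(b) Put $x_n=2^{nr}\tau_n$. Splitting the sum at $n=k$ bounds $2^{kr}\mu\{|\sum_n2^nh_n|>2^{k+1}\}$ by
\begin{equation*}
\Big(\sum_{n\ge k}2^{(n-k)(1-r/a_0)}x_n^{1/a_0}\Big)^{a_0}+\Big(\sum_{n<k}2^{(n-k)(1-r/a_1)}x_n^{1/a_1}\Big)^{a_1}.
\end{equation*}
Both kernels are summable. Sum over $k$ using Young's convolution inequality.
\end{proof}

\begin{theorem}\label{thm:main}
Let $M$ be a tame surface and $2<p<\infty$. Then $(R_p)$ holds if and only if there is $s>p$ for which both $(A_s)$ and $(C_s)$ hold.
\end{theorem}

\begin{proof}
\textbf{Necessity.}
We use two known results.
\begin{itemize}
\item On a complete noncompact manifold, $\cR$ is bounded on $L^a$ for $1<a\le2$ \cite{CJLL}. So $\cR^*$ is bounded on $L^a$ for $2\le a<\infty$.
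\item If an operator is bounded on $L^a$ for all $a$ in an open interval, then the exponents in that interval at which it is bounded below form an open set. This is \v{S}ne\u{\i}berg's lemma \cite{Sn}; see \cite[Appendix]{ABES}.
\end{itemize}

Assume $(R_p)$. Then $\Pi=\cR\cR^*$ is bounded on $L^p$. By Lemma \ref{lem:hodge}, $(A_p)$ holds, hence so does $(A_{p_1})$ for some $p_1>p$. The operator
\begin{equation*}
h\mapsto(\cR^*h,\ h-\Pi h)
\end{equation*}
is therefore bounded on $L^a$ for $2\le a\le p_1$. It is bounded below on $L^p$, since $h=\cR\cR^*h+(h-\Pi h)$. So it is bounded below on $L^s$ for some $s\in(p,p_1)$. It sends $\nabla u$ to $(\Delta^{1/2}u,0)$, which proves $(R_s)$. Now $(A_s)$ follows from $(A_{p_1})$, and $(C_s)$ from Proposition \ref{prop:nec}.

\textbf{Sufficiency.}
Put $r=p'$ and fix $s'<q<a<r$. Let $u\in C_c^\infty(M)$, and let $h$ be a smooth compactly supported form with $\norm h_r\le1$. Write $\Pi h=\nabla f$. Then $f\in\cD$, $\norm{\nabla f}_r\lesssim1$ and $\langle h,\nabla u\rangle=\cE(f,u)$. We may assume $f$ is not constant.

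We first cut $f$ into bumps by Lipschitz truncation in the metric $g_0$. Extend $f$ by zero to $\widehat X$, let $H$ be the uncentred maximal function of $|df|_{g_0}$ on $(\widehat X,g_0)$, and put $\Omega_k=\{x\in X^\circ:H(x)>2^k\}$. We have the standard bounds
\begin{equation*}
|f(x)-f(y)|\lesssim\dist(x,y)\big(H(x)+H(y)\big),\qquad|f(x)|\lesssim\dist(x,\partial X)H(x),
\end{equation*}
the second when $\partial X\ne\emptyset$. They show that $f$ is $C2^k$-Lipschitz on $X\sm\Omega_k$. Let $f^k$ be an extension of this restriction to $X$ with the same Lipschitz constant.

Let $k_0$ be the largest integer with $\Omega_{k_0}=X^\circ$. If $\partial X=\emptyset$, take $f^{k_0}$ to be constant, equal to a value of $f$ on $X\sm\Omega_{k_0+1}$. Otherwise take $f^{k_0}=0$. For large $k$ we have $f^k=f$. For $k\ge k_0$, the function $f^{k+1}-f^k$ is $C2^k$-Lipschitz and bounded by $C2^kd_k$, where $d_k=\min(1,\dist(\cdot,X\sm\Omega_k))$.

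Cover $\Omega_k$, with bounded overlap, by discs $B\subset\Omega_k$ of radius comparable to $d_k$. Multiplying $f^{k+1}-f^k$ by a Whitney partition of unity gives functions $f_{k,B}\in\cD$, supported in $B$, with
\begin{equation*}
\nabla f=\sum_{k,B}\nabla f_{k,B},\qquad|df_{k,B}|_{g_0}\le C_12^k .
\end{equation*}
The series converges in $L^r$ by dominated convergence. Given $\varepsilon\in(0,1)$, keep finitely many terms, making an error of at most $\varepsilon$ in $L^r$.

Let $\cB_n$ consist of the retained pairs $(k,B)$ with $2^{n-1}<C_12^kw_B^{-1/2}\le2^n$. Put
\begin{equation*}
F_n=2^{-n}\sum_{\cB_n}f_{k,B},\qquad\tau_n=\sum_{\cB_n}\tau_B .
\end{equation*}
Since $w^{1-r/2}$ is an $A_r$ weight, the weighted maximal theorem gives
\begin{equation}\label{eq:levels}
\sum_n2^{nr}\tau_n\lesssim\sum_k2^{kr}\int_{\Omega_k}w^{1-r/2}\,d\nu\lesssim\norm{\nabla f}_r^r\lesssim1 .
\end{equation}
Within $\cB_n$ we have $2^{-n}|\nabla f_{k,B}|\le\gamma_B$, and the dyadic range of $w_B$ determines $k$ up to a bounded error. So Proposition \ref{prop:approx} applies to each $F_n$, with $C_0$ independent of $n$. Let $\beta_n$ be the function it provides, and put $\beta=\sum_n2^n\beta_n$.

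By Lemma \ref{lem:elem}(a), $\norm{\Delta^{1/2}\beta_n}_1$ and $\norm{\Delta^{1/2}\beta_n}_2^2$ are at most $C_\varepsilon\tau_n$. Apply Lemma \ref{lem:elem}(b) and \eqref{eq:levels}, once with exponents $(1,2)$ and once with $(a,2)$. We obtain
\begin{equation*}
\norm{\Delta^{1/2}\beta}_r\le C_\varepsilon',\qquad\norm{\nabla(f-\beta)}_r\le C\varepsilon,
\end{equation*}
with $C$ independent of $\varepsilon$. Therefore
\begin{equation*}
\langle h,\nabla u\rangle=\langle\Delta^{1/2}\beta,\Delta^{1/2}u\rangle+\cE(f-\beta,u)\le C_\varepsilon'\norm{\Delta^{1/2}u}_p+C\varepsilon\norm{\nabla u}_p .
\end{equation*}
Take the supremum over $h$ and choose $\varepsilon$ with $C\varepsilon\le1/2$. As $\norm{\nabla u}_p$ is finite, $(R_p)$ follows.
\end{proof}

Together with \cite{CJLL}, this describes the whole range.

\begin{corollary}
Let $M$ be a complete noncompact orientable surface that has finite topological type, or is parabolic of finite genus. Let
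\begin{equation*}
p_*=\sup\big(\{2\}\cup\{s>2:(A_s)\text{ and }(C_s)\text{ hold}\}\big).
\end{equation*}
For $1<p<\infty$, the Riesz transform is bounded on $L^p(M)$ exactly when $p\le2$ or $p<p_*$.
\end{corollary}

\begin{remark}
If $\log w\notin\mathrm{BMO}(X)$, then every $(A_s)$ fails, and so $(R_p)$ fails for all $p>2$. We do not know whether $(A_p)$ and $(C_p)$ already imply $(C_s)$ for some $s>p$. The answer does not affect the corollary.
\end{remark}

\section{Examples of the two obstructions}

For a metric $w|dz|^2$ on $\CC$ minus a polar set, the proof of Lemma \ref{lem:hodge} also works with the Euclidean background metric. We may therefore test $(A_p)$ on Euclidean discs, and we do so below.

\begin{example}
The graphs constructed in \cite{Am} have spine $\NN$, with a finite graph of diameter $O(n)$ attached at $n$. The first $n$ of these have $\simeq n^D$ vertices in total, where $D>1$. When they are trees, the two-dimensional thickening is a tame surface.

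Let $A_1$ and $A_0$ be its parts over $[1,n]$ and $[2n,\infty)$. A linear ramp along the spine gives $\capa_{p'}(A_1,A_0)\lesssim n^{1-p'}$. Suppose a set of area $cn^D$ is removed, with $c$ small. Then $A_1$ and $A_0$ still contain half of the area of two thickened vertices at distance $O(n)$. The local Poincar\'e inequality along a path between them gives $\capa_2\gtrsim1/n$. So $(C_p)$ would force
\begin{equation*}
n^{-1/2}\lesssim n^{D(1/p-1/2)}\,n^{-1/p},
\end{equation*}
which is false for every $p>2$. This is Amenta's obstruction.
\end{example}

\begin{example}
The catenoid is $\CC\sm\{0\}$ with $w=(1+|z|^{-2})^2$. Here $w^{1-p/2}\simeq\min(1,|z|^{2p-4})$, so $(A_p)$ holds for all $p>2$. The two ends can be separated with finite $p'$-capacity. After area $m\ge2$ is removed, their $2$-capacity is still $\gtrsim1/\log m$. So $(C_p)$ fails for all $p>2$.
\end{example}

When the conformal factor is doubling, the two conditions merge into one.

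\begin{corollary}
Let $M=(\CC,w|dz|^2)$ be complete, and suppose $\mu$ is doubling on Euclidean discs. For $p>2$, $(R_p)$ holds if and only if $w$ is a Muckenhoupt weight of class $A_{p/(p-2)}$.
\end{corollary}

\begin{proof}
Note that $w\in A_{s/(s-2)}$ exactly when $(A_s)$ holds and $\mu(B)\lesssim\tau_B$ for all discs.

Assume $(R_p)$. Take $s$ from Theorem \ref{thm:main} and put $q=s'$. For $A_1=B$ and $A_0=3B\sm2B$, a bump gives $\capa_q(A_1,A_0)\lesssim\tau_B^{1-q/2}$. Let $\mu(E)\le c\mu(B)$ with $c$ small. By doubling, the measure of subdiscs of $3B$ decays like a power of their radius. So the difference of the normalised restrictions of $\mu$ to $A_1\sm E$ and $A_0\sm E$ has bounded logarithmic energy. Hence $\capa_2(A_1\sm E,A_0\sm E)\gtrsim1$. Now $(C_s)$ gives $\mu(B)\lesssim\tau_B$, and $w\in A_{s/(s-2)}\subset A_{p/(p-2)}$.

Conversely, if $w\in A_{p/(p-2)}$, then $w\in A_{s/(s-2)}$ for some $s>p$. It remains to check $(C_s)$. Let $q=s'$, $f\in\cF$ and $\lambda>0$. Let $\Omega$ be the union of the discs on which the Euclidean mean of $|df|$ exceeds $\lambda w_B^{1/2}$. For each such disc, H\"older's inequality gives $\lambda^q\mu(B)\simeq\lambda^q\tau_B\lesssim\int_B|\nabla f|^q$. By Vitali's lemma, $\mu(\Omega)\lesssim\lambda^{-q}\norm{\nabla f}_q^q$.

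On $\Omega$, replace $f$ by its means on Whitney discs, glued by a partition of unity. The new function has Euclidean gradient $\lesssim\lambda w_B^{1/2}$ on each Whitney disc $B$. Outside $\Omega$ it equals $f$, and there $|\nabla f|\le\lambda$. Its energy is thus $\lesssim\lambda^{2-q}\norm{\nabla f}_q^q$. Take $E=\Omega$ and $\lambda=Cm^{-1/q}\norm{\nabla f}_q$.
\end{proof}

For the cone-like metrics $w=(1+|z|^2)^{\alpha-1}$ with $\alpha>1$, the range is $p<2\alpha/(\alpha-1)$, in agreement with \cite{Li}. Here $(A_p)$ fails from that exponent onwards.

\section{Proof of Lemma \ref{lem:LZ}}\label{sec:LZ}

\begin{proof}
Replacing $f$ by $\operatorname{sgn}(f)(|f|-\delta)_+$ and using Fatou's lemma, we may assume that $f$ vanishes near $\partial X$. Let $Y$ be the diffusion generated by $-\Delta$, with initial measure $\mu$. Let $\xi$ be an independent exponential time of mean $t$. The restriction of $\pi_t$ to $\{x\in M\}$ is the law of $(Y_0,Y_\xi)$.

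Suppose first that $Y$ has infinite lifetime. For fixed $\ell$, the Lyons--Zheng decomposition \cite{LZ}, \cite[Theorem 5.7.1]{FOT} reads
\begin{equation*}
f(Y_\sigma)-f(Y_0)=\tfrac12I_\sigma-\tfrac12\big(\widehat I_\ell-\widehat I_{\ell-\sigma}\big)\qquad(0\le\sigma\le\ell).
\end{equation*}
Here $I$ is the It\^o integral of $\nabla f$ along $Y$. The process $\widehat I$ is the same integral along the path reversed at time $\ell$, which has the same law.

The right side makes sense for any square integrable vector field $h$ in place of $\nabla f$, and is linear in $h$. Let $S(h)$ be $t^{-1/2}$ times the supremum of its modulus over $\sigma\le\ell$, for $\ell=\xi$. By the Burkholder--Davis--Gundy inequality,
\begin{equation}\label{eq:BDG}
\mathbb E\,S(h)^a\lesssim\mathbb E\Big(\frac1t\int_0^\xi|h|^2(Y_\sigma)\,d\sigma\Big)^{a/2}.
\end{equation}
For $a\ge2$, Jensen's inequality and stationarity bound this by $C\norm h_a^a$. That proves (a).

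For (b), write $\nabla f=h_1+h_2$, where $h_1=\nabla f\,\one_{\{|\nabla f|^2\le V\}}$. The hypothesis implies that $|h_1|J_t|h_1|$ has norm at most $\varepsilon$ on $L^2$. By the Markov property, the right side of \eqref{eq:BDG} for $h=h_1$ and $a=4$ equals
\begin{equation*}
2\big\langle|h_1|^2,J_t|h_1|^2\big\rangle\le2\varepsilon\,\cE(f).
\end{equation*}
Also $\mathbb E\,S(h_2)^2\lesssim\norm{h_2}_2^2$. Since $S(\nabla f)\le S(h_1)+S(h_2)$, we have
\begin{equation*}
S(\nabla f)^2\,\one_{\{S(\nabla f)>\lambda\}}\lesssim\lambda^{-2}S(h_1)^4+S(h_2)^2,
\end{equation*}
and (b) follows.

In general $Y$ is a time change of Brownian motion on $X$ and does not hit $Z$. So it can die only by reaching $\partial X$. Increase $w$ in a thin collar of $\partial X$, disjoint from the support of $f$, so that $w\ge\dist(\cdot,\partial X)^{-2}$ near $\partial X$. The new diffusion has infinite lifetime. The norms of $h_1$ and $h_2$ are unchanged, and the hypothesis of (b) still holds for $|h_1|^2$, as the measure has only increased.

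The two diffusions agree until they enter the collar. So the estimates above bound the supremum of $t^{-1/2}|f(Y_\sigma)-f(Y_0)|$ over times $\sigma\le\xi$ preceding that entrance. Now shrink the collar. These suprema increase to a limit that dominates $|D_tf(Y_0,Y_\xi)|$, because $f$ vanishes along the final stretch of a dying path. Monotone convergence finishes the proof.
\end{proof}

\end{document}
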